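\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\rT}{{\rm T}}
\newcommand{\cD}{\mathcal D}
\newcommand{\bx}{\mathbf x}
\newcommand{\Lip}{\operatorname{Lip}}

\begin{document}

\title{On the smoothness of Lipschitz KAM tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37J40, 37J51; Secondary 37J35, 37C15, 37E40}

\begin{abstract}
We prove a Lipschitz version of the regularity theorem of KAM theory. For a $C^\infty$ Tonelli Hamiltonian with any number of degrees of freedom, every bi-Lipschitz hull function with Diophantine frequency is $C^\infty$. The result is not perturbative, and the regularity assumed does not depend on the Diophantine exponent. It comes from a statement with no arithmetic in it: an invariant Lipschitz Lagrangian graph on which the flow is minimal and equi-Lipschitz is $C^\infty$. The proof renormalizes the two-point boundary value problem along the graph. As byproducts, a KAM torus can break down only if the bi-Lipschitz constant of its hull function blows up, and a bi-Lipschitz conjugacy between a smooth diffeomorphism and a Diophantine translation of $\T^n$ is smooth.
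\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Invariant Lagrangian tori arise in two rather different ways. Liouville's theorem and KAM theory produce smooth tori, on which the motion is smoothly conjugate to a linear flow. Variational methods, and limits of smooth tori, produce invariant graphs that are only known to be Lipschitz. It is a basic problem to decide when an object of the second kind is of the first kind. Sorrentino's weak Liouville theorem \cite{Sor} (see also \cite{BS}) gives an answer in the presence of integrals of motion: $n$ independent integrals of class $C^k$ force the Aubry sets to be $C^k$ Lagrangian graphs. For a single torus, with no integrals, the classical answer is the regularity theorem of KAM theory, which we now recall.

Let $M$ be a closed connected $n$-dimensional $C^\infty$ manifold. Let $H:\rT^*M\to\R$ be a \emph{Tonelli Hamiltonian}: here this means that $H$ is $C^\infty$ and superlinear in the fibers, with positive definite fiberwise Hessian $H_{pp}$. A vector $\omega\in\R^n$ is \emph{non-resonant} if $k\cdot\omega\ne0$ for all $k\in\Z^n\setminus\{0\}$. It is \emph{Diophantine} with exponent $\tau$ if $|k\cdot\omega|\ge c|k|^{-\tau}$ for some $c>0$ and all such $k$. A \emph{hull function} of frequency $\omega$ is a homeomorphism $h:\T^n\to M$ such that each curve $t\mapsto h(\theta+t\omega)$ is the projection of an orbit of $H$.

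\medskip
\noindent{\bf Theorem [Salamon--Zehnder].} {\it There is a number $\ell(\tau)$, growing linearly with $\tau$, with the following property. If $M=\T^n$ and $\omega$ is Diophantine with exponent $\tau$, then every hull function of frequency $\omega$ that is a diffeomorphism of class $C^{\ell(\tau)}$ is $C^\infty$.}
\medskip

\noindent See \cite{SZ}, and \cite{Sal,GL,CL} for variants and refinements.

\begin{remark}
The proofs smooth the given torus and feed it to a Newton scheme. The initial derivatives pay for the small divisors, so their number grows with $\tau$, and hence with $n$. Some regularity assumption appears to be unavoidable: Koch \cite{Koch} proved that there are analytic Hamiltonians having a golden mean invariant torus with a continuous, non-differentiable conjugacy. Far below $\ell(\tau)$, the closest result known to us is due to Arnaud \cite{Arn}: an invariant Lagrangian graph whose dynamics is bi-Lipschitz conjugate to a rotation is $C^1$.
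\end{remark}

Can a torus have a regularity strictly between these two results? We shall show that it cannot.

\begin{definition}
A \emph{Lipschitz KAM torus} of frequency $\omega$ is the invariant subset of $\rT^*M$ filled by the orbits over the curves $t\mapsto h(\theta+t\omega)$, where $h$ is a bi-Lipschitz hull function and $\omega$ is non-resonant.
\end{definition}

\noindent{\bf Theorem \ref{thmKAM} (Lipschitz KAM tori are smooth).} {\it Every Lipschitz KAM torus of a Tonelli Hamiltonian is a $C^\infty$ Lagrangian graph. If its frequency is Diophantine, then its hull function is a $C^\infty$ diffeomorphism.}
\medskip

The Hamiltonian need not be close to integrable, and nothing is assumed about the orbits near the torus. The first assertion holds for Liouville frequencies as well, whereas the second can fail for them (Remark \ref{remsharp}). The first assertion is a case of the following result.

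\medskip
\noindent{\bf Theorem \ref{thmgraph}.} {\it Let $\La$ be a Lipschitz Lagrangian graph invariant under a Tonelli flow. If the flow on $\La$ is minimal and equi-Lipschitz, or if it preserves a continuous Riemannian metric, then $\La$ is $C^\infty$.}
\medskip

The main idea is to study the orbits of length $T$ with prescribed endpoints near those of an orbit on $\La$. The derivatives of this boundary value problem along $\La$ are well defined even though $\La$ is rough. We use three facts.
\begin{itemize}
\item On small balls, the linearized dynamics along $\La$ is nearly constant, uniformly in time [Lemma \ref{lemflat}].
\item When $T$ is multiplied by $m$, the derivatives of a given order are multiplied by at most $Cm^2$, up to products of lower order ones. The factor $m^2$ is due only to components that are almost entirely tangent to $\La$ [Lemma \ref{lemcomp}].
\item These components are tangential derivatives of the linearized dynamics, so they disappear under a blow-up. It follows that all derivatives grow more slowly than any power of $T$ [Proposition \ref{propkey}].
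\end{itemize}
On the other hand, the boundary value problem determines $\La$ up to an error $O(1/T)$. Smoothness follows, and no small divisor appears until the very last step.

Several ingredients are borrowed. The linear theory is that of Green bundles, as used in \cite{Arn}. Estimating the derivatives of iterates and then interpolating is the strategy of Herman \cite{Her79} and Yoccoz \cite{Yoc} on the circle. Rescaling long orbit segments goes back to MacKay \cite{MK}, and the proof by blow-up is modelled on Simon's proof of the Schauder estimates \cite{Sim}.

As a byproduct we obtain a continuation criterion for KAM tori (Corollary \ref{corbreak}), which replaces the high Sobolev norms of \cite{CL} by Lipschitz constants. We also settle the bi-Lipschitz case of Herman's question on the smoothness of conjugacies to Diophantine translations of $\T^n$ (see \cite{FK} and Proposition \ref{propdiffeo}). We prove nothing about conjugacies that are only continuous or H\"older.

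Section \ref{seclin} describes the linearized dynamics along an invariant graph and states the main estimate. Section \ref{secmain} deduces the theorems from this estimate, which is proved in Section \ref{secproof}. Appendix \ref{app} gives applications to twist maps, non-convex Hamiltonians, torus diffeomorphisms and weakly integrable systems.

\section{Invariant graphs and their linearized dynamics}\label{seclin}

Let $\pi:\rT^*M\to M$ be the projection. Let $\La$ be a \emph{Lipschitz Lagrangian graph}, that is, the graph of a Lipschitz closed $1$-form $\eta$. To treat flows and maps together, we let $f$ be a $C^\infty$ symplectic diffeomorphism between two neighborhoods of $\La$ with $f(\La)=\La$. For a flow, $f$ is the time-one map. The induced map $g=\pi\circ f\circ\eta$ is a bi-Lipschitz homeomorphism of $M$. We call the dynamics \emph{equi-Lipschitz} if $\sup_t\Lip(g^t)<\infty$, where $t$ ranges over all positive and negative times.

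Fix a finite atlas of $M$, each of whose charts extends to a neighborhood of the closure of its domain. Derivatives are computed in these charts and in the induced coordinates on $\rT^*M$.

The set $\cD$ of differentiability points of $\eta$ has full measure, and it is invariant because $\eta=f\circ\eta\circ g^{-1}$. For $x\in\cD$ the matrix $D\eta(x)$ is symmetric, so
\[
(\delta x,\delta p)\longmapsto(u,\nu)=(\delta x,\ \delta p-D\eta(x)\delta x)
\]
is a symplectic identification of $\rT_{\eta(x)}\rT^*M$ with $\rT_xM\times\rT_x^*M$. It takes the tangent space of $\La$ to $\{\nu=0\}$. Since $Df^t$ is symplectic and preserves these tangent spaces, it has the form
\begin{equation}\label{eqlin}
(u,\nu)\longmapsto\big(a_t(u+S_t\nu),\ a_t^{-\top}\nu\big),\qquad a_t=Dg^t(x),
\end{equation}
where $S_t=S_t(x):\rT_x^*M\to\rT_xM$ is symmetric. The chain rule gives
\begin{equation}\label{eqcocycle}
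S_{t+s}(x)=S_t(x)+a_t(x)^{-1}S_s(g^tx)\,a_t(x)^{-\top}.
\end{equation}
For a flow these formulas hold for all real times. If the dynamics is equi-Lipschitz, then $|a_t^{\pm1}|\le C$ and $|S_t|\le C|t|$.

\begin{definition}
We say that $\La$ is \emph{twisted} if there are $C$ and $T_0$ such that $S_T(x)$ is invertible and $|S_T(x)^{-1}|\le C/T$ for all $x\in\cD$ and all integers $T\ge T_0$.
\end{definition}

\begin{lemma}\label{lemtwist}
If $\La$ is invariant under a Tonelli flow and the dynamics on it is equi-Lipschitz, then $\La$ is twisted.
\end{lemma}

\begin{proof}
By the variational equation, $S_s(x)=sH_{pp}(\eta(x))+O(s^2)$ as $s\to0$, uniformly on $\cD$. Hence $S_{1/l}$ is uniformly positive definite for some large integer $l$. By \eqref{eqcocycle}, $S_T$ is a sum of $lT$ uniformly positive definite terms.
\end{proof}

The next lemma is essentially Arnaud's theorem \cite{Arn}.

\begin{lemma}\label{lemC1}
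If $\La$ is twisted and the dynamics is equi-Lipschitz, then $\eta$ is $C^1$.
\end{lemma}

\begin{proof}
Write the differential of $\pi\circ f^T$ at $\eta(x)$ as $\alpha_T\delta x+\beta_T\delta p$. On $\cD$ we have $\beta_T=a_TS_T$, so $|\beta_T^{-1}|\le C/T$. By continuity this holds on all of $M$. Thus $\beta_T^{-1}\alpha_T$ is continuous in $x$, and it does not depend on the chart at $g^Tx$. On $\cD$ we also have $\alpha_T+\beta_TD\eta=a_T$, that is,
\[
D\eta+\beta_T^{-1}\alpha_T=S_T^{-1}=O(1/T).
\]
So $D\eta$ agrees almost everywhere with a uniform limit of continuous functions.
\end{proof}

We also need the following fact, which is a case of the results of Coronel, Navas and Ponce \cite{CNP}.

\begin{lemma}\label{lemmetric}
A minimal equi-Lipschitz action of $\Z$ or $\R$ on $M$ by $C^1$ diffeomorphisms preserves a continuous Riemannian metric.
\end{lemma}

\begin{proof}
The inner products on $\rT_xM$ form a symmetric space of non-positive curvature, and linear isomorphisms induce isometries between these spaces. In the resulting bundle over $M$, let $Z$ be the closure of the union of all push-forwards of a fixed Riemannian metric. It is compact and invariant, and its fibers $Z_x$ are non-empty.

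The map $x\mapsto Z_x$ is upper semicontinuous, so by Fort's theorem it has a point of continuity for the Hausdorff distance. Its oscillation $o(x)$ at $x$ is an upper semicontinuous function of $x$. It is invariant, since $Dg^t$ is continuous and acts isometrically. By minimality the closed invariant sets $\{o\ge\delta\}$, $\delta>0$, are empty, so $x\mapsto Z_x$ is continuous. The circumcenter of $Z_x$ depends continuously and equivariantly on $Z_x$, and is the required metric.
\end{proof}

For the rest of this section we assume:
\begin{equation}\label{hyp}
\text{$\eta$ is $C^1$, $\La$ is twisted, and $g$ preserves a continuous Riemannian metric.}
\end{equation}
Then $\cD=M$, the dynamics is equi-Lipschitz, and $a_t$, $S_t$ are continuous in $x$. The family $\{a_t\}$ need not be equicontinuous, but it is so in the mean. The argument for this is Reshetnyak's \cite{Res}. Let $B$ be the unit ball of $\R^n$.

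\begin{lemma}\label{lemflat}
Let $\rho_j\to0$ and $t_j\in\Z\setminus\{0\}$, and suppose that $y_j$ and $g^{t_j}y_j$ converge. Use charts around the two limits. Then, along a subsequence, the functions
\[
z\mapsto a_{t_j}(y_j+\rho_jz),\qquad z\mapsto t_j^{-1}S_{t_j}(y_j+\rho_jz)
\]
converge in $L^1(B)$ to constant matrices.
\end{lemma}

\begin{proof}
After linear changes of coordinates, the invariant metric is Euclidean at both limit points. Set
\[
G_j(z)=\rho_j^{-1}\big(g^{t_j}(y_j+\rho_jz)-g^{t_j}y_j\big).
\]
On every fixed ball, $G_j$ and $G_j^{-1}$ are $(1+o(1))$-Lipschitz. So a subsequence converges locally uniformly to a linear isometry $G$, and $DG_j\to G$ weakly in $L^2(B)$. The squared Hilbert--Schmidt norm of $DG_j$ tends uniformly to $n$, which is that of $G$. Hence the convergence is strong. This proves the first assertion.

Since $t_j$ was arbitrary, the mean oscillation of $a_t$ on $y_j+\rho_jB$ tends to zero uniformly in $t$. The function $S_1$ is continuous and the maps $g^t$ are equi-Lipschitz. So the same is true of the uniformly bounded functions $a_t^{-1}(S_1\circ g^t)\,a_t^{-\top}$. By \eqref{eqcocycle}, $t_j^{-1}S_{t_j}$ is an average of these functions. It is therefore bounded, with mean oscillation tending to zero.
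\end{proof}

We now introduce the boundary value problem. Call $T$ \emph{admissible} if it is a power of two and $T\ge T_0$. For such $T$ the matrix $a_TS_T$ is invertible. Hence $(\pi,\pi\circ f^T)$ is a $C^\infty$ diffeomorphism from a neighborhood of $\La$ onto a neighborhood of the graph of $g^T$. A pair $(x,y)$ near this graph thus determines an orbit segment of length $T$ going from $x$ to $y$. Let
\[
P_T^-(x,y)\in\rT_x^*M,\qquad P_T^+(x,y)\in\rT_y^*M
\]
be its initial and final momenta. Set
\[
F_T(x_-,x,x_+)=T\big(P_T^+(x_-,x)-P_T^-(x,x_+)\big),\qquad
\gamma_T(y)=(g^{-T}y,\,y,\,g^Ty).
\]
The function $F_T$ is $C^\infty$ near $\gamma_T(M)$ and vanishes on it. The equation $F_T=0$ says that two consecutive segments fit together into one orbit. For $k\ge1$ define
\[
V_k(T)=\sup_{y\in M}\big|D^kF_T(\gamma_T(y))\big|,
\]
where the supremum also runs over all choices of charts at the three points. Only derivatives at points of $\gamma_T(M)$ occur, so the size of the domain of $F_T$ will never matter.

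\begin{proposition}\label{propkey}
Assume \eqref{hyp}. For all $k\ge1$ and $\e>0$ there is $C$ such that the following hold for every admissible $T$.
\begin{itemize}
\item[{\rm (i)}] $V_k(T)\le CT^\e$.
\item[{\rm (ii)}] Let $\Psi_T(x,z)$ be the position at time $T$ of the segment of length $2T$ from $x$ to $z$. Then $|D^k\Psi_T|\le CT^\e$ on the graph of $g^{2T}$.
\end{itemize}
\end{proposition}

\noindent The proof is given in Section \ref{secproof}.

\section{The regularity theorems}\label{secmain}

We first state the results in full.

\begin{theorem}\label{thmgraph}
Let $\La\subset\rT^*M$ be a Lipschitz Lagrangian graph invariant under the flow of a Tonelli Hamiltonian. Suppose that the flow on $\La$ is minimal and equi-Lipschitz, or that it preserves a continuous Riemannian metric. Then $\La$ is $C^\infty$. Moreover, for all $k\ge1$ and $\e>0$,
\begin{equation}\label{eqgrowth}
\sup_M|D^kg^t|\le C_{k,\e}\,(1+t)^\e\qquad(t\ge0).
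\end{equation}
The same holds for a twisted Lipschitz Lagrangian graph invariant under a $C^\infty$ symplectic map, with the same assumption on its dynamics.
\end{theorem}

\begin{theorem}[{\bf Lipschitz KAM tori are smooth}]\label{thmKAM}
Let $h:\T^n\to M$ be a bi-Lipschitz hull function of a Tonelli Hamiltonian, with non-resonant frequency $\omega$. Then the corresponding invariant torus is a $C^\infty$ Lagrangian graph. If $\omega$ is Diophantine, then $h$ is a $C^\infty$ diffeomorphism.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thmgraph}]
In both cases the dynamics is equi-Lipschitz. By Lemmata \ref{lemtwist}, \ref{lemC1} and \ref{lemmetric}, assumption \eqref{hyp} holds. Below, $\e>0$ is arbitrarily small, and the constants depend on $\e$ and on the order of differentiation.

Write $P_T=P_T^-$. A derivative of $P_T(x,y)$ involving the variable $y$ equals $-1/T$ times a derivative of $F_T$. So, by Proposition \ref{propkey}(i),
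\begin{equation}\label{eqmixed}
\big|\partial_x^i\partial_y^lP_T(x,g^Tx)\big|\le CT^{-1+\e}\qquad(i\ge0,\ l\ge1).
\end{equation}
In a chart for $x$, define the $C^1$ functions
\[
\Pi_k^T(x)=(\partial_x^kP_T)(x,g^Tx),\qquad k\ge0 .
\]
They do not depend on the chart for $y$, and $\Pi_0^T=\eta$.

Differentiate the identity $P_{2T}(x,z)=P_T(x,\Psi_T(x,z))$ $k$ times in $x$. Apart from $\partial_x^kP_T$, each term on the right is a derivative as in \eqref{eqmixed} multiplied by derivatives of $\Psi_T$. By Proposition \ref{propkey}(ii),
\[
|\Pi_k^{2T}-\Pi_k^T|\le CT^{-1+\e}.
\]
Hence, as $T\to\infty$ through powers of two, $\Pi_k^T$ converges uniformly to a limit $\Pi_k$, with error $O(T^{-1+\e})$. On the other hand, \eqref{eqmixed} and the bound on $Dg^T$ give
\[
D\Pi_k^T=\Pi_{k+1}^T+O(T^{-1+\e}).
\]
Thus $\Pi_k$ is $C^1$ and $D\Pi_k=\Pi_{k+1}$. Since $\Pi_0=\eta$, the form $\eta$ is $C^\infty$ and $\Pi_k=D^k\eta$.

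It remains to prove \eqref{eqgrowth}. The map $g^T$ is now smooth, and $y=g^Tx$ solves
\[
T\big(P_T(x,y)-\eta(x)\big)=0 .
\]
We have just seen that all derivatives of the left side are $O(T^\e)$ on the graph of $g^T$. By \eqref{eqlin}, its derivative in $y$ is $TS_T^{-1}a_T^{-1}$, which has a bounded inverse. Implicit differentiation gives \eqref{eqgrowth} when $t$ is a power of two.

For a general integer $t\ge1$, write $g^t$ as a composition of $l\le1+\log_2t$ such iterates. For $2\le j\le k$, their derivatives of order $j$ are bounded by $K^{j-1}$, where $K=Ct^\e$. By the chain rule, the $j$-th derivatives of the partial compositions satisfy an inhomogeneous linear recursion. Its propagators are first derivatives of iterates of $g$, hence bounded. By induction on $j$ its source terms are $O(K(lK)^{j-2})$, so its solution is $O((lK)^{j-1})$. This gives \eqref{eqgrowth} for integer $t$. For a flow, compose with a map $g^s$, $0\le s\le1$.
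\end{proof}

The Diophantine condition enters only through the next lemma. For a map, ``Diophantine'' means that $(\omega,1)\in\R^{n+1}$ is Diophantine.

\begin{lemma}\label{lemconj}
Let $(g^t)$ be a $C^\infty$ action of $\R$ or $\Z$ on $M$ satisfying \eqref{eqgrowth}. Let $h:\T^n\to M$ be a bi-Lipschitz homeomorphism with $g^t(h(\theta))=h(\theta+t\omega)$, where $\omega$ is Diophantine. Then $h$ is a $C^\infty$ diffeomorphism.
\end{lemma}

\begin{proof}
Choose a smooth map $\Theta:M\to\T^n$ so close to $h^{-1}$ that $h^{-1}=\Theta+\psi$ with $\psi:M\to\R^n$ Lipschitz. The conjugacy equation gives
\[
\psi-\psi\circ g^t=\Theta\circ g^t-\Theta-t\omega\pmod{\Z^n}.
\]
So the bounded function $\psi-\psi\circ g^t$ is smooth, with $C^k$ norm $O((1+t)^\e)$. Let $\psi_T$ be its average over $0\le t<T$. Then $\|\psi_T\|_{C^k}\le CT^\e$ for all $k$ and $\e$.

The function $(\psi-\psi_T)\circ h$ is a Birkhoff average of the Lipschitz function $\psi\circ h$ under the linear action. Let $b$ be the mean of $\psi\circ h$. Mollifying $\psi\circ h$ at scale $\delta$ changes it by $O(\delta)$. By the Diophantine condition, the mollified function minus $b$ is the coboundary of a function of size $O(\delta^{-l})$, for some fixed $l$. Therefore
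\[
\|\psi-b-\psi_T\|_{C^0}\le C(\delta+\delta^{-l}/T)=2CT^{-\sigma}
\qquad\text{for }\delta=T^{-\sigma},\ \sigma=\tfrac1{l+1}.
\]
Interpolating between $C^0$ and $C^{2k}$, we get $\|\psi_{2T}-\psi_T\|_{C^k}\le CT^{(\e-\sigma)/2}$. For $\e<\sigma$ this is summable over powers of two. Hence $\psi$ is $C^\infty$, and so is $h^{-1}$. Being bi-Lipschitz, $h^{-1}$ is a diffeomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmKAM}]
Let $K(\theta)\in\rT^*M$ be the initial point of the orbit over $t\mapsto h(\theta+t\omega)$, and let $\phi^t$ be the Hamiltonian flow. The speeds of these curves are bounded, so $K$ takes values in a compact set. For small $s>0$, the map $(\pi,\pi\circ\phi^s)$ is bi-Lipschitz on this compact set, because $H_{pp}$ is positive definite. It sends $K(\theta)$ to $(h(\theta),h(\theta+s\omega))$. Hence $K$ is Lipschitz, and $\La=K(\T^n)$ is the graph of the Lipschitz form $\eta=K\circ h^{-1}$.

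We show that $\La$ is Lagrangian by Herman's argument \cite{Her89}. The bounded measurable form $K^*(dp\wedge dx)$ is invariant under the linear flow, so it is constant almost everywhere by ergodicity. It is the distributional differential of $K^*(p\,dx)$, so its mean is zero. Thus it vanishes, and $\eta$ is closed.

The flow $g^t=h(h^{-1}(\cdot)+t\omega)$ is minimal and equi-Lipschitz. Theorem \ref{thmgraph} and Lemma \ref{lemconj} complete the proof.
\end{proof}

\begin{corollary}\label{corbreak}
Let $H_j\to H$ be Tonelli Hamiltonians converging in $C^2$ on compact sets, and let $\omega$ be Diophantine. Suppose that each $H_j$ has a smooth hull function $h_j$ of frequency $\omega$, and that $H$ has none. Then $\Lip(h_j)+\Lip(h_j^{-1})\to\infty$.
\end{corollary}

\begin{proof}
Otherwise a subsequence of $h_j$ converges uniformly to a bi-Lipschitz homeomorphism $h$. Along it the curves $t\mapsto h_j(\theta+t\omega)$ have bounded speed, so the orbits over them stay in a compact set and subconverge to orbits of $H$. Thus $h$ is a hull function of $H$. It is smooth by Theorem \ref{thmKAM}, which is a contradiction.
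\end{proof}

\section{Proof of Proposition \ref{propkey}}\label{secproof}

We assume \eqref{hyp}. The letter $C$ denotes constants that may depend on $f$, $\La$, the atlas and the order of differentiation. They never depend on $T$, on the base point or on the integer $m$ below. Constants that also depend on $m$ are written $C(m)$.

Fix $y\in M$ and an admissible $T$. Write $a_t=a_t(y)$, $S_t=S_t(y)$, and
\[
y_i=g^{iT}y,\qquad \Sigma_i=T^{-1}\big(S_{iT}-S_{(i-1)T}\big).
\]
By \eqref{eqcocycle} and twistedness,
\begin{equation}\label{eqbounds}
|\Sigma_i^{\pm1}|\le C,\qquad |S_{\pm mT}^{-1}|\le\frac{C}{mT}\quad(m\ge1).
\end{equation}
Write tangent vectors at $y_i$ in the form $a_{iT}u_i$, with $u_i\in\rT_yM$. By \eqref{eqlin}, the variation of the segment from $y_{i-1}$ to $y_i$ with these boundary values has $\nu=T^{-1}\Sigma_i^{-1}(u_i-u_{i-1})$. The terms involving $D\eta$ cancel in $F_T$. Hence the value of $DF_T(\gamma_T(y_i))$ on $(a_{(i-1)T}u_{i-1},\,a_{iT}u_i,\,a_{(i+1)T}u_{i+1})$ is
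\begin{equation}\label{eqDF}
a_{iT}^{-\top}\Big(\Sigma_i^{-1}(u_i-u_{i-1})-\Sigma_{i+1}^{-1}(u_{i+1}-u_i)\Big).
\end{equation}
In particular $V_1(T)\le C$.

Let $m\ge2$ be a power of two, and fix a chart at each $y_i$, $|i|\le m$. A triple $X=(x_{-m},x_0,x_m)$ near $\gamma_{mT}(y)$ determines two segments of length $mT$. Let $x_i(X)$ be their positions at the times $iT$, and put $\bx_i=(x_{i-1},x_i,x_{i+1})$. Then
\begin{equation}\label{eqrenorm}
F_T(\bx_i(X))=0\quad(0<|i|<m),\qquad F_{mT}(X)=mF_T(\bx_0(X)).
\end{equation}
For $k\ge2$, let $R_k(T)$ be the sum of all products $V_{k_1}(T)\cdots V_{k_s}(T)$ with
\[
s\ge2,\qquad k_1,\dots,k_s\ge2,\qquad (k_1-1)+\dots+(k_s-1)=k-1 .
\]
Thus $R_2=0$, and $R_k$ involves only $V_2,\dots,V_{k-1}$.

\begin{lemma}\label{lemcomp}
Let $k\ge2$ and let $\xi$ be a tangent vector with $|\xi|\le1$. At the point $X=\gamma_{mT}(y)$ the following hold.
\begin{itemize}
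\item[{\rm (a)}] $Dx_i\,\xi=a_{iT}u_i$, where $|u_i|\le C$ and $|u_i-u_{i-1}|\le C/m$.
\item[{\rm (b)}] $|D^kx_i|\le C(m)\big(V_k(T)+R_k(T)\big)$.
\item[{\rm (c)}] With $J_i=D\bx_i\,\xi$,
\[
\big|D^kF_{mT}[\xi^k]\big|\le Cm\sum_{|i|<m}\big|D^kF_T(\gamma_T(y_i))[J_i^k]\big|+C(m)R_k(T).
\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) By \eqref{eqlin}, $u_i=u_0+S_{iT}S_{mT}^{-1}(u_m-u_0)$ for $0\le i\le m$. The same formula holds for $-m\le i\le0$ with $-m$ in place of $m$. Now use \eqref{eqbounds}.

(b) We argue by induction on $k$. By the chain rule,
\begin{equation}\label{eqchain}
D^k(F_T\circ\bx_i)=DF_T[D^k\bx_i]+D^kF_T[(D\bx_i)^k]+E_i .
\end{equation}
Here $E_i$ is a sum of terms $D^lF_T[D^{k_1}\bx_i,\dots,D^{k_l}\bx_i]$ with $2\le l\le k-1$ and $k_1+\dots+k_l=k$. In such a term every $k_j$ is less than $k$, and at least one is larger than $1$. By (a) and the induction hypothesis, $|E_i|\le C(m)R_k(T)$.

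Write $D^kx_i[\xi^k]=a_{iT}\hat u_i$. Since $x_{-m},x_0,x_m$ are coordinates of $X$, we have $\hat u_{-m}=\hat u_0=\hat u_m=0$. Put $\nu_i=\Sigma_i^{-1}(\hat u_i-\hat u_{i-1})$. From \eqref{eqrenorm}, \eqref{eqchain} and \eqref{eqDF},
\[
|\nu_i-\nu_{i+1}|\le C(m)\big(V_k(T)+R_k(T)\big)\qquad(0<|i|<m).
\]
Moreover $\Sigma_1\nu_1+\dots+\Sigma_m\nu_m=0$, and $\Sigma_1+\dots+\Sigma_m=S_{mT}/T$ has a bounded inverse. These facts bound $\nu_1,\dots,\nu_m$, and hence $\hat u_1,\dots,\hat u_m$, as required. The negative indices are treated in the same way.

(c) Let $w\in\rT_yM$ be a unit vector. Apply (a) to the vector $(0,w,0)$, and call the resulting vectors $w_i$. Then $w_0=w$, $w_{\pm m}=0$ and $|w_i|\le C$. The covector $\Sigma_i^{-1}(w_i-w_{i-1})$ is constant for $1\le i\le m$, and also for $-m<i\le0$.

Regard the $a_{iT}w_i$ as constant vectors in the charts. By \eqref{eqrenorm}, for all $X$ near $\gamma_{mT}(y)$,
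\[
\langle F_{mT}(X),w\rangle=m\sum_{|i|<m}\big\langle F_T(\bx_i(X)),\,a_{iT}w_i\big\rangle .
\]
Differentiate $k$ times in the direction $\xi$ and use \eqref{eqchain}. By \eqref{eqDF}, summation by parts and the symmetry of $\Sigma_i$, the terms containing $DF_T$ add up to
\[
m\sum_{i=-m+1}^{m}\big\langle\Sigma_i^{-1}(w_i-w_{i-1}),\ \hat u_i-\hat u_{i-1}\big\rangle .
\]
This sum telescopes on each half, and so it vanishes. The remaining terms give the stated bound.
\end{proof}

A symmetric multilinear map is bounded by a constant times its supremum on the diagonal. So (a) and (c) imply
\begin{equation}\label{eqcrude}
V_k(mT)\le Cm^2V_k(T)+C(m)R_k(T).
\end{equation}

\begin{proof}[Proof of Proposition \ref{propkey}]
Part (ii) follows from (i) and from Lemma \ref{lemcomp}(a),(b) with $m=2$. To prove (i), fix $\e>0$ and an integer $r\ge3$ with $\e(r-1)>2$. Set
\[
N(T)=\max\Big\{1,\ \max_{2\le k\le r}V_k(T)^{1/(k-1)}\Big\}.
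\]
We shall show that $N(T)T^{-\e}$ is bounded. This suffices, since $\e$ can be taken arbitrarily small and $r$ arbitrarily large.

Suppose it is unbounded. Choose admissible $T_j\to\infty$ at which $N(T)T^{-\e}$ is at least as large as at all smaller admissible times, and along which it tends to infinity. Put $\rho_j=1/N(T_j)$, so that $\rho_j\to0$. For $2\le k\le r$ and $q$ a power of two, define
\[
v_k(q)=\limsup_{j\to\infty}\ \rho_j^{k-1}V_k(T_j/q).
\]
The choice of $T_j$ gives $N(T_j/q)\le q^{-\e}N(T_j)$ for large $j$. Hence
\begin{equation}\label{eqmargin}
v_k(q)\le q^{-\e(k-1)} .
\end{equation}

\smallskip
\noindent{\bf Claim.} {\it $v_k(q)=0$ for all $q$ and all $2\le k\le r-1$.}
\smallskip

Assume the claim for the moment. Then $\rho_j^{r-1}R_r(T_j/m)\to0$ for each $m$. By \eqref{eqcrude} and \eqref{eqmargin},
\[
v_r(1)\le Cm^2v_r(m)\le Cm^{2-\e(r-1)} .
\]
Letting $m\to\infty$ gives $v_r(1)=0$. Thus $\rho_j^{k-1}V_k(T_j)\to0$ for all $2\le k\le r$. This contradicts $\rho_jN(T_j)=1$ and proves (i).

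We prove the claim by induction on $k$. Suppose it holds for all smaller orders, which is no assumption when $k=2$. Then $\rho_j^{k-1}R_k(T_j/q)\to0$ for every $q$. We shall show that
\begin{equation}\label{eqneutral}
v_k(q)\le C\,v_k(mq)
\end{equation}
for all powers of two $m\ge2$ and $q$, with $C$ independent of $m$. By \eqref{eqmargin}, letting $m\to\infty$ then gives $v_k(q)=0$.

Fix $m$ and $q$, and write $T=T_j/(mq)$. We pass to subsequences freely.

\smallskip
\emph{Step 1: choice of the base point.} Choose points $y^j$, and charts, for which $\rho_j^{k-1}|D^kF_{mT}(\gamma_{mT}(y^j))|$ tends to $v_k(q)$. We may assume that each sequence $g^{iT}y^j$, $|i|\le m$, converges. From now on we use a fixed chart around each of the limits. A change of charts alters $|D^kF_{mT}|$ by at most a factor $C$ and an additive term $C(V_1+\dots+V_{k-1})(mT)$. The latter is $o(\rho_j^{1-k})$. So in the new charts
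\begin{equation}\label{eqlower}
v_k(q)\le C\liminf_{j\to\infty}\ \rho_j^{k-1}\big|D^kF_{mT}(\gamma_{mT}(y^j))\big| .
\end{equation}

By Lemma \ref{lemflat}, we may assume that the finitely many functions
\begin{equation}\label{eqfunctions}
z\mapsto a_{iT}(y^j+\rho_jz),\qquad z\mapsto T^{-1}S_{iT}(y^j+\rho_jz)\qquad(|i|\le m)
\end{equation}
converge in $L^1(B)$ to constants $\bar a_i$ and $\bar S_i$. There are then points $z_j\to0$ at which their values converge to these constants.

Replace $y^j$ by $y^j+\rho_jz_j$. The maps $\gamma_{mT}$ are equi-Lipschitz, and $\rho_j^kV_{k+1}(mT)$ is bounded because $k+1\le r$. So this changes $\rho_j^{k-1}D^kF_{mT}$ by $O(|z_j|)$, and \eqref{eqlower} remains true. Now the functions \eqref{eqfunctions} converge to their constant limits both in $L^1(\frac12B)$ and at $z=0$. We may assume that they also converge almost everywhere on $\frac12B$.

\smallskip
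\emph{Step 2: the tangential components vanish.} Fix $i$ with $|i|<m$, and put
\[
\Gamma_j(z)=\gamma_T\big(g^{iT}(y^j+\rho_jz)\big),\qquad
c_j(z)=\rho_j^{-1}\big(\Gamma_j(z)-\Gamma_j(0)\big).
\]
The maps $c_j$ are equi-Lipschitz. On $\frac12B$ they converge uniformly to the linear map
\[
c(z)=(\bar a_{i-1}z,\ \bar a_iz,\ \bar a_{i+1}z).
\]
By \eqref{eqDF} and \eqref{eqbounds}, $DF_T(\Gamma_j(z))$ is a fixed continuous function of the values of \eqref{eqfunctions}. Hence
\begin{equation}\label{eqconst}
DF_T(\Gamma_j(z))-DF_T(\Gamma_j(0))\longrightarrow0\qquad\text{for almost every }z\in\tfrac12B .
\end{equation}
By \eqref{eqmargin}, we may assume that $\rho_j^{l-1}D^lF_T(\Gamma_j(0))$ converges to a symmetric $l$-linear map $B_l$, for each $2\le l\le r-1$.

We use Taylor's formula along a path. Let $\Phi$ be smooth near a $C^1$ path $\zeta:[0,1]\to\R^d$ of length $\lambda$, and let $Q_s$ be its Taylor polynomial of degree $p$ at $\zeta(s)$. Then
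\[
\frac{d}{ds}Q_s(\zeta(1))=\frac1{p!}\,D^{p+1}\Phi(\zeta(s))\big[\dot\zeta(s),\,(\zeta(1)-\zeta(s))^p\big].
\]
Therefore $|\Phi(\zeta(1))-Q_0(\zeta(1))|\le\lambda^{p+1}\sup_s|D^{p+1}\Phi(\zeta(s))|$. Only derivatives at points of the path appear in this bound.

Apply it with $\Phi=DF_T$, $p=r-2$ and $\zeta(s)=\Gamma_j(sz)$. This path lies in $\gamma_T(M)$ and has length at most $C\rho_j|z|$. Since $\rho_j^{r-1}V_r(T)\le1$ for large $j$, we get
\[
\Big|DF_T(\Gamma_j(z))-DF_T(\Gamma_j(0))-\sum_{l=2}^{r-1}\frac{\rho_j^{l-1}}{(l-1)!}\,D^lF_T(\Gamma_j(0))\big[c_j(z)^{l-1},\,\cdot\,\big]\Big|\le C|z|^{r-1}.
\]
Let $j\to\infty$ and use \eqref{eqconst}. The polynomial
\[
\sum_{l=2}^{r-1}\frac1{(l-1)!}\,B_l\big[c(z)^{l-1},\,\cdot\,\big]
\]
has degree at most $r-2$ and is $O(|z|^{r-1})$ near the origin, so it is zero. Its homogeneous part of degree $k-1$ gives
\begin{equation}\label{eqvanish}
B_k\big[c(z)^{k-1},\,\cdot\,\big]=0\qquad\text{for all }z\in\R^n .
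\end{equation}

\smallskip
\emph{Step 3: conclusion.} Apply Lemma \ref{lemcomp} at $y=y^j$. By part (a), $J_i=t_i+e_i$, where
\[
t_i=\big(a_{(i-1)T}u_i,\ a_{iT}u_i,\ a_{(i+1)T}u_i\big),\qquad |t_i|\le C,\qquad |e_i|\le C/m .
\]
By Step 1, $t_i-c(u_i)\to0$ as $j\to\infty$, uniformly for $|\xi|\le1$. Expand $D^kF_T[(t_i+e_i)^k]$ by multilinearity. By \eqref{eqvanish}, the terms with at most one factor $e_i$ are $o(\rho_j^{1-k})$. The other terms are bounded by $Cm^{-2}V_k(T)$.

There are $2m-1$ values of $i$. So part (c) of the lemma gives
\[
\rho_j^{k-1}\big|D^kF_{mT}(\gamma_{mT}(y^j))\big|\le Cm\cdot2m\cdot m^{-2}\,\rho_j^{k-1}V_k(T)+o(1).
\]
Together with \eqref{eqlower}, this is \eqref{eqneutral}. The claim and the proposition are proved.
\end{proof}

\appendix
\section{Examples and further applications}\label{app}

We begin with area-preserving twist maps. By Birkhoff's theorem, their essential invariant curves are Lipschitz graphs.

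\begin{proposition}
Let $\La$ be an essential invariant curve, with irrational rotation number $\omega$, of a $C^\infty$ area-preserving positive twist map of $\T\times\R$.
\begin{itemize}
\item[{\rm i)}] If the dynamics on $\La$ is bi-Lipschitz conjugate to a rotation, then $\La$ is $C^\infty$. If moreover $\omega$ is Diophantine, the conjugacy is $C^\infty$.
\item[{\rm ii)}] For Lebesgue almost every $\omega$, if $\La$ is the graph of a $C^{2+\sigma}$ function for some $\sigma>0$, then $\La$ is $C^\infty$.
\end{itemize}
\end{proposition}

\begin{proof}
i) The twist condition says that $a_1S_1$ is positive, and $a_1$ is positive and bounded. So $S_1$ is uniformly positive, and $\La$ is twisted by \eqref{eqcocycle}. Apply Theorem \ref{thmgraph} and Lemma \ref{lemconj}.

ii) For almost every $\omega$ and every $\delta>0$ there is $c>0$ with $|\omega-p/q|\ge cq^{-2-\delta}$ for all rationals $p/q$. For such $\omega$, every $C^{2+\sigma}$ circle diffeomorphism with rotation number $\omega$ is $C^1$-conjugate to the rotation \cite{KT}. Now use i).
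\end{proof}

For $C^1$ tori, convexity can be replaced by the usual Kolmogorov condition.

\begin{proposition}
Let $H$ be any $C^\infty$ Hamiltonian on $\rT^*\T^n$, and let $\La$ be the invariant graph of a closed $C^1$ form $\eta$. Suppose that a $C^1$ diffeomorphism $h$ conjugates the flow on $\La$ to a non-resonant linear flow, and that the matrix
\[
Q=\int_{\T^n}Dh^{-1}\,(H_{pp}\circ\eta\circ h)\,Dh^{-\top}\,d\theta
\]
is invertible. Then $\La$ is $C^\infty$. If the frequency is Diophantine, then $h$ is $C^\infty$.
\end{proposition}

\begin{proof}
The flow preserves the push-forward of the flat metric by $h$. By \eqref{eqcocycle}, $\frac{d}{dt}S_t=a_t^{-1}(H_{pp}\circ\eta\circ g^t)\,a_t^{-\top}$. By unique ergodicity, $T^{-1}S_T\circ h$ converges uniformly to $Dh\,Q\,Dh^\top$. So $\La$ is twisted for the time-one map, and Theorem \ref{thmgraph} and Lemma \ref{lemconj} apply.
\end{proof}

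Any smooth dynamical system can be realized on the zero section of a cotangent bundle. This gives a statement in which no Hamiltonian appears.

\begin{proposition}\label{propdiffeo}
If a $C^\infty$ diffeomorphism or flow on a closed manifold is bi-Lipschitz conjugate to a Diophantine translation or linear flow on $\T^n$, then the conjugacy is $C^\infty$.
\end{proposition}

\begin{proof}
For a vector field $Y$, apply Theorem \ref{thmKAM} to Ma\~n\'e's Hamiltonian $H=\langle p,Y\rangle+\frac12|p|^2$. For a diffeomorphism $g$, let $f$ be the time-one map of $\frac12|p|^2$ followed by the cotangent lift of $g$. The zero section is invariant under $f$, its dynamics is $g$, and $S_1$ is positive definite. So it is twisted, and Theorem \ref{thmgraph} and Lemma \ref{lemconj} apply.
\end{proof}

Finally, the graphs of the weak Liouville theorem may be much smoother than the integrals used to find them.

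\begin{proposition}
Let $H$ be a $C^\infty$ Tonelli Hamiltonian with $n$ integrals of motion of class $C^2$, independent at every point but not necessarily in involution. Then all its Aubry sets are $C^\infty$ Lagrangian graphs.
\end{proposition}

\begin{proof}
By \cite{Sor}, each Aubry set is a $C^1$ Lagrangian graph invariant under the flows of the integrals. Their Hamiltonian vector fields form a continuous frame on this graph, and the frame is invariant under the flow of $H$. The metric that makes it orthonormal is continuous and invariant, so Theorem \ref{thmgraph} applies.
\end{proof}

\begin{remark}\label{remsharp}
The following standard examples show the role of the hypotheses. Let $\omega=(\omega',\omega_n)$ be non-resonant, with $\omega'\in\R^{n-1}$ not Diophantine. Choose $k_j\in\Z^{n-1}$ with $|k_{j+1}|\ge2|k_j|>0$ and $|k_j\cdot\omega'|\le|k_j|^{-j}$, and put
\[
\psi(\theta')=\sum_j|k_j|^{-3/2}\cos(2\pi k_j\cdot\theta').
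\]
Then $\psi$ is $C^1$ but not $C^2$, while $\chi=\omega'\cdot\nabla\psi$ is $C^\infty$.

({\it i}) The map $h(\theta)=(\theta',\theta_n+\psi(\theta'))$ is a $C^1$ hull function for Ma\~n\'e's Hamiltonian of the vector field $(\omega',\omega_n+\chi)$. So the Diophantine condition cannot be dropped from the second assertion of Theorem \ref{thmKAM}.

({\it ii}) The Hamiltonian $\omega'\cdot p-\chi(x)$ on $\rT^*\T^{n-1}$ preserves the graph of $d\psi$, and the flow on this graph is linear. Replacing the exponent $3/2$ by $5/2$ makes the graph $C^1$ but not $C^2$. So the twist cannot be dropped from Theorem \ref{thmgraph}.
\end{remark}

\end{document}
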